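\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\CC}{\mathbb C}\newcommand{\QQ}{\mathbb Q}\newcommand{\KK}{\mathbb K}
\newcommand{\A}{\mathcal A}\newcommand{\C}{\mathcal C}\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}\newcommand{\K}{\mathcal K}\newcommand{\M}{\mathcal M}
\newcommand{\OO}{\mathcal O}\newcommand{\W}{\mathcal W}\newcommand{\Y}{\mathcal Y}
\newcommand{\Z}{\mathcal Z}\newcommand{\fX}{\mathfrak X}\newcommand{\fM}{\mathfrak M}
\newcommand{\g}{\mathfrak g}
\newcommand{\CH}{{\rm CH}}\newcommand{\NS}{{\rm NS}}\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ext}{{\rm Ext}}\newcommand{\End}{{\rm End}}\newcommand{\supp}{{\rm supp}}

\begin{document}
\title[The weak splitting property]{The weak splitting property holds for hyper-K\"ahler varieties with $b_2\neq 4$}
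\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a projective hyper-K\"ahler manifold. Beauville conjectured that every polynomial relation among divisor classes which holds in the cohomology of $X$ already holds in its rational Chow ring. We prove the conjecture when $b_2(X)\geq 5$ and the deformation type of $X$ satisfies the SYZ conjecture. This covers the four known deformation types. With the recent proof of the SYZ conjecture, it covers every $X$ with $b_2(X)\neq 4$. We construct a locally free Fourier--Mukai kernel in each such deformation type by quantizing a pair of Lagrangian fibrations, with no hypothesis on their singular fibers. We also show that an autoequivalence which acts trivially on cohomology acts on the Chow ring as an automorphism of $X$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Relations among divisors in the Chow ring}
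By an \emph{irreducible holomorphic symplectic manifold (IHSM)} we mean a compact K\"ahler manifold $X$, with trivial fundamental group, whose holomorphic $2$-forms are the multiples of a symplectic form $\sigma$. We write $2n$ for its dimension and $q$ for the Beauville--Bogomolov--Fujiki form. Verbitsky showed that $x^{n+1}=0$ for every $x\in H^2(X,\CC)$ with $q(x)=0$ \cite{Ve1}.

Assume that $X$ is projective, and let $\CH(X)$ be its Chow ring with rational coefficients. One says that $X$ has the \emph{weak splitting property} if the cycle class map is injective on the subalgebra generated by divisors. Beauville conjectured that this is always so, as a consequence of an expected multiplicative splitting of the Bloch--Beilinson filtration \cite{Be}. He showed that the property is equivalent to
\begin{equation}\label{eq-wsp}
D^{n+1}=0\ \text{ in }\CH(X)_\CC,\quad\text{for all }D\in\NS(X)_\CC\text{ with }q(D)=0 .
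\end{equation}

We say that a deformation type \emph{satisfies SYZ} if every nef line bundle $L$ with $q(L)=0$, on every IHSM of that type, is semiample.

\begin{thm}\label{thm-main}
Let $X$ be a projective IHSM with $b_2(X)\geq 5$, whose deformation type satisfies SYZ. Then $X$ has the weak splitting property.
\end{thm}

The proof is completed in Section \ref{sec-proof}. The four known deformation types satisfy SYZ \cite{BaM,Ma2,Yo,MR,MO,SV}. The main theorem of the recent preprint \cite{OA} states that every deformation type does. If $b_2(X)=3$, then the Picard number is one and (\ref{eq-wsp}) is vacuous. We obtain the following, where only the second part depends on \cite{OA}.

\begin{cor}\label{cor-main}
The weak splitting property holds for
\begin{enumerate}
\item every projective IHSM of $K3^{[n]}$, generalized Kummer, OG6, or OG10 type;
\item every projective IHSM with $b_2\neq 4$.
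\end{enumerate}
\end{cor}

For $K3$ surfaces the result is due to Beauville and Voisin \cite{BV}, and we assume from now on that $n\geq2$. Voisin treated Fano varieties of lines on cubic fourfolds and Hilbert schemes of few points \cite{Vo}. Maulik and Negu\c{t} treated all Hilbert schemes of points on $K3$ surfaces \cite{MN} (see also \cite{Ob}), and Fu treated generalized Kummer varieties of abelian surfaces \cite{Fu}. These proofs use the explicit geometry of the variety and do not apply to its deformations.

The closest result to ours is due to Rie\ss\ \cite{Ri2}. She deduced the property from the existence of rational Lagrangian fibrations, whenever $\NS(X)$ contains a non-zero isotropic vector. This left the anisotropic N\'eron--Severi lattices, of ranks $2$, $3$, and $4$, for which no birational model of $X$ is fibered. We are not aware of a treatment of that case in the literature, even for the $K3^{[n]}$-type.

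\subsection{Fourier--Mukai kernels and their action on the Chow ring}
Theorem \ref{thm-main} rests on two statements about derived categories. The first is proved in Section \ref{sec-kernel}.

\begin{thm}\label{thm-kernel}
Every deformation type with $b_2\geq5$ which satisfies SYZ contains projective IHSMs $Y_1$ and $Y_2$ admitting an equivalence $D^b(Y_1)\to D^b(Y_2)$ whose Fourier--Mukai kernel is a vector bundle.
\end{thm}

Such kernels are the basis of Markman's proof that rational Hodge isometries are algebraic in the $K3^{[n]}$-type \cite{Ma1}. He obtains them from $K3$ surfaces through the McKay correspondence. Kernels for the generalized Kummer type appear in \cite{DWZ}. The idea of combining two Lagrangian fibrations is due to Kapustka and Kapustka \cite{KK}, and Hartlieb and Shah applied it to the OG10 type \cite{HS}. Those two papers rely on Poincar\'e sheaves over the singular fibers. We avoid them by passing to a non-commutative deformation.

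Write $v(F):=ch(F)\sqrt{td}$ for the Mukai vector. Our conventions for twisted sheaves are in Section \ref{sec-semireg}. The second statement requires no assumption on the deformation type and is proved in Section \ref{sec-trivial}.

\begin{thm}\label{thm-trivial}
Let $X$ be a projective IHSM, let $\alpha\in H^2(X,\mu_r)$, and let $K$ be the kernel of an autoequivalence of $D^b(X,\alpha)$. Assume that $v(K)$ is cohomologous to the diagonal. Then $v(K)\in\CH(X\times X)$ is the graph of an automorphism of $X$ which acts trivially on $H^*(X,\QQ)$.
\end{thm}

For untwisted $K3$ surfaces this is a theorem of Huybrechts \cite{Hu2}. His proof uses the formal non-projective deformations of \cite{HMS}. We use the same deformations and add a generic gerbe.

\subsection{Outline of the proof of Theorem \ref{thm-main}}
It suffices to prove (\ref{eq-wsp}) for a very general $X$ of Picard number two. The essential case is that in which $\NS(X)_\QQ$ is similar to the norm form of a real quadratic field $\mathsf k$.

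\underline{Step 1:} (One kernel.) We choose a member of the deformation type with two Lagrangian fibrations. Each fibration yields a moduli space of stable sheaves supported on its fibers, about whose singularities we know nothing. We quantize the variety and deform both moduli spaces with it. Quantizations are known to be dual to commutative or gerby deformations in other settings \cite{Ar,BBP}. The gain here is that the generic fiber of the main component of each deformed moduli space contains no complete curve along which the support is constant. The criterion of Bridgeland and Maciocia \cite{BrM} then applies, and Theorem \ref{thm-kernel} follows.

\underline{Step 2:} (Deforming the kernel.) As in \cite{Ma1}, the kernel deforms as a twisted bundle along the graph of a Hodge similarity. Density of monodromy orbits then gives an equivalence $\Phi:D^b(X,\alpha)\to D^b(Y,\alpha')$ for the given $X$, after a birational modification (Proposition \ref{prop-spread}).

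\underline{Step 3:} (An arithmetic group acting on the Chow ring.) The line bundles on $X$ and on $Y$ generate a group of autoequivalences, which acts on cohomology through $SL_2(\mathsf k)$. Theorem \ref{thm-trivial} lifts the relations in that group to the Chow ring. The relations coming from units of $\mathsf k$ force an action of $\mathfrak{sl}_2\times\mathfrak{sl}_2$, whose two raising operators are multiplication by the two isotropic classes. This action implies (\ref{eq-wsp}).

\subsection{Why is the case $b_2=4$ excluded?}
A lattice of rank four need not contain an isotropic vector, so Step 1 may fail to start. Moreover, a variety with $b_2=4$ and Picard number two has a closed monodromy orbit, so Step 2 does not reach it. No IHSM with $b_2<7$ is known. Voisin's stronger conjecture, in which the Chern classes of $X$ are adjoined to the divisors \cite{Vo}, is not proved here.

\section{Lie algebra relations from the units of a real quadratic field}

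Let $\mathsf k$ be a real quadratic field. Write elements of $\mathsf k\otimes\CC=\CC\times\CC$ as $a=(a_+,a_-)$. Set
\[
u^+(a):=\begin{pmatrix}1&a\\0&1\end{pmatrix},\qquad
u^-(b):=\begin{pmatrix}1&0\\b&1\end{pmatrix}.
\]
Fix a non-zero ideal $\mathfrak a$ in the ring of integers of $\mathsf k$. Let $\Gamma\subset SL_2(\mathsf k)$ be generated by $u^\pm(\mathfrak a)$. Let $V$ be a complex vector space, possibly of infinite dimension, with nilpotent endomorphisms $e_\pm,f_\pm$ satisfying $[e_+,e_-]=[f_+,f_-]=0$. Set $e_a:=a_+e_++a_-e_-$ and $f_b:=b_+f_++b_-f_-$.

The following is an elementary substitute for the superrigidity of Hilbert modular groups \cite{Se}.

\begin{prop}\label{prop-sl2}
Assume that $\Gamma$ acts on $V$ in such a way that $u^+(a)$ acts as $\exp(e_a)$ and $u^-(b)$ acts as $\exp(f_b)$, for all $a,b\in\mathfrak a$. Then $(e_+,[e_+,f_+],f_+)$ and $(e_-,[e_-,f_-],f_-)$ are commuting $\mathfrak{sl}_2$-triples.
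\end{prop}

\begin{proof}
If $x:=1+ab$ is invertible, then
\[
u^-(-b/x)\,u^+(a)\,u^-(b)\,u^+(-a/x)={\rm diag}(x,x^{-1}).
\]
Let $S\subset\CC^4$ be the irreducible hypersurface $x_+x_-=1$. Consider the function
\[
T(a,b):=\exp(-f_{b/x})\exp(e_a)\exp(f_b)\exp(-e_{a/x})
\]
on $S$. It is regular and takes values in a finite dimensional subspace of $\End(V)$.

Fix a non-zero $b_0\in\mathfrak a$, and a unit $\epsilon\equiv1\pmod{b_0\mathfrak a}$ of norm one and infinite order. For every non-zero $b\in\mathfrak a$, there are infinitely many $j$ such that $a:=(\epsilon^j-1)/b$ lies in $\mathfrak a$. The resulting points $(a,b)$ are therefore Zariski dense in $S$. At such a point $T(a,b)$ is the action of ${\rm diag}(\epsilon^j,\epsilon^{-j})\in\Gamma$.

Define $\tau(x):=T((x-1)/b_0,b_0)$ on the torus $x_+x_-=1$. Density gives
\[
T(a,b)=\tau(1+ab),\qquad \tau(x)e_a=e_{x^2a}\tau(x),\qquad \tau(x)f_b=f_{b/x^2}\tau(x).
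\]
Let $H$ be the derivative of $\tau$ with respect to $x_+$ at $1$. The last two identities give $[H,e_\pm]=\pm2e_\pm$ and $[H,f_\pm]=\mp2f_\pm$. The quadratic terms of the first show that $[e_a,f_b]-a_+b_+H$ vanishes on the tangent cone $a_+b_++a_-b_-=0$ of $S$ at the origin. Hence
\[
[e_+,f_-]=[e_-,f_+]=0,\qquad [e_+,f_+]-[e_-,f_-]=H.
\]
In particular $[e_-,f_-]$ commutes with $e_+$ and $f_+$. So $[e_+,f_+]$ has the same brackets with $e_+$ and $f_+$ as $H$ has. The second triple is treated in the same way, with $-H$ in place of $H$.
\end{proof}

\section{Quantization of coherent sheaves}\label{sec-quant}

We collect the results on deformation quantization which are used in Section \ref{sec-kernel}. Let $X$ be a projective IHSM and set $R:=\CC[[\hbar]]$. Let $\A$ be a DQ-algebroid in the sense of \cite{KS}, quantizing $(X,\sigma)$, with its reduction modulo $\hbar$ identified with $\OO_X$. A coherent sheaf \emph{quantizes} if it is the reduction of a coherent $\A$-module without $\hbar$-torsion. Signs and factors of $2\pi i$ are absorbed in the normalization of the period.

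\smallskip\noindent
(Q1) \emph{Periods} \cite{PS,Po,BGNT}. Given $\theta\in\NS(X)_\QQ$ and $s\in R$, there is such an algebroid $\A_c$ with period
\[
c=\sigma/\hbar+\theta+s\hbar\bar\sigma .
\]
It is the twist of the canonical algebroid by the flat gerbe $\exp(2\pi i(\theta+s\hbar\bar\sigma))$. If a line bundle $L$ quantizes, then the endomorphisms of its quantization form a sheaf of algebras. This sheaf of algebras is Morita equivalent to $\A_c$ and has period $c-c_1(L)$. It is algebraic \cite{BK}, and so are its coherent modules \cite{Ch}.

\smallskip\noindent
(Q2) \emph{Lagrangian tori} \cite{DS}. Let $F\subset X$ be a Lagrangian abelian variety. A projectively flat bundle on $F$ with $c_1/{\rm rank}=\theta|_F$ quantizes. Indeed, $\bar\sigma|_F=0$, so the bundle is a local system twisted by the above gerbe, and one tensors it with the simple module along $F$.

\smallskip\noindent
(Q3) \emph{The index theorem} \cite{BNT,BG}. Assume that some line bundle quantizes over $\A_c$. If a coherent sheaf $G$ quantizes, then the components of $v(G)e^{-c}$ in $H^j(X,\CC((\hbar)))$ vanish for $j>2n$. This is proved for sheaves of algebras, to which one reduces by (Q1).

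\smallskip\noindent
(Q4) \emph{Finiteness and duality} \cite[Ch.~3, 6, 7]{KS}. The complex $R\Hom(G,G')$ of two coherent $\A$-modules is perfect over $R$. After inverting $\hbar$, a trace identifies its dual with $R\Hom(G',G)[2n]$. If both supports are Lagrangian, then $R\mathcal Hom(G,G')[n]$ becomes a perverse sheaf after inverting $\hbar$.

\smallskip
A \emph{family} of modules over a projective $R$-scheme $S$ is a compatible system of flat families over the schemes $S/\hbar^k$. The relative $R\Hom$ of two families is a perfect complex, which commutes with base change and satisfies the same duality. The direct image of a family on $X$ has coherent cohomology. These assertions follow from their reductions modulo $\hbar$, given the trace and Grothendieck's existence theorem.

Nieper's formula \cite{Ni} states that there are constants $C\neq0$ and $r_0$ with
\begin{equation}\label{eq-nieper}
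\int_Xe^x\sqrt{td_X}=C\,(q(x)-r_0)^n,\qquad x\in H^2(X,\CC).
\end{equation}

\begin{lem}\label{lem-line}
If $q(c-c_1(L))=r_0$, then the line bundle $L$ quantizes over $\A_c$.
\end{lem}

\begin{proof}
The obstruction at order $k$ lies in $H^2(\OO_X)=\CC\bar\sigma$. It can be cancelled by changing the coefficient of $\hbar^{k-1}$ in $s$. So $L$ quantizes for some period $c'$ which differs from $c$ only in the value of $s$. Now (Q3) and (\ref{eq-nieper}) give $q(c'-c_1(L))=r_0$. This equation determines $s$, since $q(\sigma,\bar\sigma)\neq0$. Thus $c'=c$.
\end{proof}

\section{A locally free kernel from two Lagrangian fibrations}\label{sec-kernel}

This section proves Theorem \ref{thm-kernel}. In Section \ref{sec-classical} we introduce a moduli space of sheaves on the fibers of a Lagrangian fibration, and in Section \ref{sec-qmoduli} we quantize it. Sections \ref{sec-nef} to \ref{sec-vertical} show that the generic fiber of its main component is an IHSM. The two fibrations are compared in Section \ref{sec-equiv}.

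\subsection{Semi-homogeneous bundles on the fibers}\label{sec-classical}

\begin{lem}\label{lem-X}
The deformation type contains a projective $X$ of Picard number two with two Lagrangian fibrations $\pi_i:X\to B_i$, $i=1,2$. Every big divisor on $X$ is ample.
\end{lem}

\begin{proof}
The K\"ahler cone is cut out of the positive cone by the MBM classes \cite{AV1}. The squares of the primitive MBM classes are bounded, since $b_2\geq5$ \cite{AV2}.

By Meyer's theorem, the lattice $H^2$ contains isotropic vectors $e,f$ with $q(e,f)>0$. Choose $t\in\{e,f\}^\perp$ with $q(t)\neq0$, and coprime positive integers $a,b$. The index of $\langle e,af+bt\rangle$ in its saturation $N$ is bounded independently of $a$ and $b$. We have
\[
q(xe+y(af+bt))=y\,\big(b^2q(t)y+2a\,q(e,f)x\big).
\]
For $a\gg b\gg0$ the non-zero values of this form all exceed any given bound in absolute value. Then $N$ contains no MBM class.

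Choose $X$ with $\NS(X)=N$. It exists and is projective, by \cite{Hu1}. Its nef cone is spanned by two rational isotropic rays, and SYZ provides the fibrations. Neither ray is big, so the pseudo-effective cone equals the nef cone.
\end{proof}

Let $\eta_i$ be the pullback of an ample class from $B_i$. Then $\eta_1+\eta_2$ is ample. All fibers of $\pi_i$ are Lagrangian \cite{Mat}. We work with $\pi_1$ until Section \ref{sec-equiv}, and we choose all parameters so that they serve for $\pi_2$ as well.

Let $X^\circ\to B_1^\circ$ be the union of the smooth fibers over the smooth locus of $B_1$. It is a torsor under an abelian scheme $A$, and $\eta_2$ defines a polarization $\phi:A\to\hat A$. Choose $m>0$ such that $\frac m2\phi^{-1}$ is a homomorphism. Pulling back the Poincar\'e bundle by its graph gives a relatively ample line bundle on $\hat A$, with polarization $m\phi^{-1}$. Let $U$ be the dual of the Fourier transform of this line bundle. On each fiber $U$ is a stable semi-homogeneous bundle, and in particular projectively flat, with $c_1/{\rm rank}=\eta_2/m$ and $\chi=1$ \cite{Mu}.

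Given $y\in X^\circ$, let $W_y$ be the pullback of $U$ by $x\mapsto x-y$ on the fiber through $y$. We regard it as a sheaf on $X$. Its Hilbert polynomial with respect to $\eta_1+\eta_2$ is
\[
\chi_j:=(mj+1)^n .
\]
The Fourier transform and the Koszul resolution of the fiber give
\begin{equation}\label{eq-orth}
\Ext^*_X(W_y,W_{y'})=0\ \text{ for }y\neq y',\qquad \dim\Ext^1_X(W_y,W_y)\leq2n .
\end{equation}

Let $M$ be the moduli space of semistable sheaves on $X$ with Mukai vector $w:=v(W_y)$. They are all stable, since $\chi_0=1$, and there is a universal sheaf $W$. By (\ref{eq-orth}), the family $W_y$ identifies $X^\circ$ with an open subscheme of $M$. Every sheaf in $M$ is supported on a single fiber of $\pi_1$, because $\eta_1w=0$. We get a \emph{support map} to $B_1$, which is a morphism on the normalization of each subvariety of $M$.

Given $\xi\in\QQ[\eta_1,\eta_2]$, let $\mu(\xi)$ be the degree two part of $p_{M*}(ch(W)\,\xi\,td_X)$. Write $\chi(G,\xi):=\int_Xch(G)\,\xi\,td_X$. Let $T$ be a one-dimensional projective scheme mapping to $M$, and set $G_T:=Rp_{X*}(W|_{T\times X})$. Riemann--Roch gives
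\begin{equation}\label{eq-degree}
\mu(\xi)\cdot[T]=\chi(G_T,\xi)-\chi(W_y,\xi)\,\chi(\OO_T).
\end{equation}
In particular $\eta:=m^{-n}\mu(\eta_1\eta_2^n/n!)$ is numerically the pullback, by the support map, of the chosen ample class of $B_1$. So $\eta$ is nef, and
\[
\mu(\xi e^{i\eta_1})\equiv\mu(\xi)+i\,\chi(W_y,\xi)\,\eta .
\]
The GIT construction of $M$ \cite[Ch.~4]{HL} shows that, for $l\gg k\gg0$, the class
\begin{equation}\label{eq-git}
\mu(e^{l(\eta_1+\eta_2)})/\chi_l-\mu(e^{k(\eta_1+\eta_2)})/\chi_k
\end{equation}
is ample.

Set $\theta:=(\eta_1+\eta_2)/m$, $\ \nu_j:=j+1/m$, and $\xi_0:=e^{-\theta}\eta_2^{n-1}/(n-1)!$.

\begin{lem}\label{lem-slope}
The class $-\mu(\xi_0)$ is nef on the fibers of the support map, and it is ample on the fibers of $X^\circ\to B_1^\circ$.
\end{lem}

\begin{proof}
Let $T$ be a curve in a fiber. Then $\mu(e^{j\eta_2})\cdot T$ is a polynomial in $\nu_j$ of degree at most $n$, and $\mu(\xi_0)\cdot T$ is its coefficient of $\nu_j^{n-1}$. We have $\chi_j=m^n\nu_j^n$. Letting first $l$ and then $k$ tend to infinity in (\ref{eq-git}) shows that this coefficient is not positive.

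On a fiber of $X^\circ$, the direct image of $W\otimes\OO(j\eta_2)$ has Chern character $\chi_j\exp(j\eta_2/(mj+1))$. Hence $\mu(\xi_0)$ restricts to $-m^{n-2}\eta_2$ there.
\end{proof}

\subsection{The quantized moduli space}\label{sec-qmoduli}
Fix $k<l$ as in (\ref{eq-git}). Fix a finite set $J\supset\{0,k,l\}$ of at least $2n+1$ non-negative integers. Let $P$ be a negative rational number such that $m^2P$ is an integer, congruent to $1$ modulo $m$, and divisible by $mj+1$ for every $j\in J$. There are such $P$ of arbitrarily large absolute value. The conditions ensure that for each $j\in J$ there is a line bundle $L_j$ with
\begin{equation}\label{eq-Lj}
\theta+c_1(L_j)=(P/\nu_j)\,\eta_1+\nu_j\,\eta_2 .
\end{equation}
The square of this class does not depend on $j$. We may therefore choose a constant $s\in\CC$ such that $c:=\sigma/\hbar+\theta+s\hbar\bar\sigma$ satisfies $q(c+c_1(L_j))=r_0$ for all $j$.

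Set $\A:=\A_c$. By Lemma \ref{lem-line} every $L_j^{-1}$ quantizes. So do the line bundles obtained by exchanging $\eta_1$ and $\eta_2$. The class
\begin{equation}\label{eq-Lambda}
\Lambda:=\mu(ch\,L_l)/\chi_l-\mu(ch\,L_k)/\chi_k
\end{equation}
differs from (\ref{eq-git}) by $\big(P(\nu_l^{-1}-\nu_k^{-1})-l+k\big)\eta$. It is thus ample for $P\ll0$, which we assume.

\begin{prop}\label{prop-moduli}
\begin{enumerate}
\item The deformations of the sheaves in $M$ to $\A$-modules are represented by the completion of a projective $R$-scheme $\M$ with special fiber $M$. There is a universal family $\W$, and each $\mu(ch\,L_j)$ is the class of a line bundle on $\M$.
\item $\M$ is smooth over $R$ along $X^\circ$.
\item Let $\Y$ be the reduced irreducible component of $\M$ containing $X^\circ$. As $P$ varies, the cycle $[\Y_0]$ of its special fiber takes only finitely many values.
\end{enumerate}
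\end{prop}

\begin{proof}
(1) Perfect complexes over $\A/\hbar^a$ form a smooth and proper category over $R/\hbar^a$ \cite{Pe}. Its simple objects without negative extensions form an algebraic space \cite{TV}. Take the open subspace whose closed points belong to $M$. It is a nilpotent thickening of $M$, and it parametrizes flat families of modules.

Let $\tilde L_j^{-1}$ be a quantization of $L_j^{-1}$. The determinant of $R\Hom(\tilde L_j^{-1},-)$ has weight $\chi_j$ under scalars. As $\chi_0=1$, the determinant for $j=0$ rigidifies the problem and yields $\W$; we normalize $W$ accordingly. These determinants lift the classes $\mu(ch\,L_j)$. So a multiple of the ample class $\Lambda$ lifts, and the formal scheme is algebraizable.

(2) Locally along $X^\circ$, the formal scheme is closed in a smooth formal $R$-scheme with the same special fiber. An equation $\hbar^ag$, with $g\not\equiv0\pmod\hbar$, would prevent the points where $g\neq0$ from lifting to $R$. But every $W_y$ quantizes, by (Q2).

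(3) The class $\bar\sigma$ vanishes on a resolution of any fiber of $\pi_1$. By strictness of the weight filtration it vanishes on the fiber itself, and hence on an analytic neighborhood of it. On that neighborhood $\A$ is independent of $s$, by (Q1). So the complete local rings of $\M$, together with their identifications modulo $\hbar$, are independent of $P$. They determine the special fiber of the union of the reduced flat components of $\M$ of relative dimension $2n$. This fixed $2n$-dimensional subscheme of $M$ contains $\Y_0$.
\end{proof}

Let $\KK$ be an algebraic closure of $\CC((\hbar))$ and set $Y:=\Y_\KK$. This is an integral variety of dimension $2n$, as the generic fiber of $\Y$ has a smooth rational point. We replace $R$ by finite extensions whenever needed. A curve $C\subset Y$ has a flat closure $\C\subset\Y$. We call $C$ \emph{vertical} if $\eta\cdot[\C_0]=0$. Equivalently, all its points specialize to sheaves supported on one and the same fiber of $\pi_1$.

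\subsection{A nef and big class}\label{sec-nef}

\begin{lem}\label{lem-nef}
For $P\ll0$ there is a nef and big $\QQ$-line bundle $\lambda$ on $Y$, such that a curve has degree zero with respect to $\lambda$ if and only if it is vertical.
\end{lem}

\begin{proof}
The class $e^{-\theta}\exp((P/\nu)\eta_1+\nu\eta_2)$ is a Laurent polynomial in $\nu$ with exponents between $-n$ and $n$. Its coefficient of $\nu^{n-1}$ is
\[
\xi:=\xi_0+Pe^{-\theta}\eta_1\eta_2^n/n! .
\]
By (\ref{eq-Lj}) and interpolation, $\xi$ is a rational combination of the classes $ch\,L_j$. Hence $\mu(\xi)\equiv\mu(\xi_0)+Pm^n\eta$ is the class of a $\QQ$-line bundle $\lambda'$ on $\Y$.

Regard $(\mu(\xi_0)+Pm^n\eta)^{2n}\cdot[\Y_0]$ as a polynomial in $P$, with the cycle $[\Y_0]$ held fixed. It has degree at most $n$. Its coefficient of $P^n$ is a positive multiple of $\mu(\xi_0)^n\eta^n\cdot[\Y_0]$, which is non-zero by Lemma \ref{lem-slope}. By Proposition \ref{prop-moduli}(3), we get $(\lambda')^{2n}\neq0$ on $Y$ for $P\ll0$.

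Let $C\subset Y$ be a curve and set $G:=G_{\C_0}$. A positive multiple of the class of $G$ is the reduction of a complex of coherent $\A$-modules, namely the direct image of $\W|_\C$. So (Q3) applies to $v(G)$. Set
\[
a:=\xi e^{\theta}\sqrt{td_X},\qquad b:=v(G)e^{-\theta},
\]
and denote their components in $H^{2i}$ by $a_i$ and $b_i$. Both vanish for $i<n-1$. Moreover $a_{n-1}=\eta_2^{n-1}/(n-1)!$ and $a_n=0$.

Apply (Q3) to $G$ and to the $L_j^{-1}$, and take the coefficient of $\hbar^0$ in degree $2n+2$. We obtain
\[
a_{n+1}=-s\,\sigma\bar\sigma\,a_{n-1},\qquad b_{n+1}=-s\,\sigma\bar\sigma\,b_{n-1}.
\]
Since $\chi(W_y,\xi)=0$, Equation (\ref{eq-degree}) gives
\[
\lambda'\cdot C=\int_Xab=\frac{-2s}{(n-1)!}\int_X\sigma\bar\sigma\,\eta_2^{n-1}\,b_{n-1}.
\]

The class $\sigma\bar\sigma\eta_2^{n-1}$ is a multiple of $\eta_1\eta_2^n$. To see this, choose the constant $\kappa$ for which $\eta_2+x\sigma+x'\bar\sigma-\kappa xx'\eta_1$ is isotropic, and take the coefficient of $xx'$ in its $(n+1)$-st power. Using (\ref{eq-degree}) again, we find that $\lambda'\cdot C$ is a constant multiple of $\eta\cdot[\C_0]$, with a constant independent of $C$. The constant is non-zero, because $(\lambda')^{2n}\neq0$. One of $\pm\lambda'$ is the required class.
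\end{proof}

We fix such a $P$ from now on.

\subsection{The minimal model}\label{sec-minimal}
Let $Q$ be the perfect complex $R\Hom(\W,\W)$ on $\Y\times_R\Y$. Its Tor-amplitude lies in $[0,2n]$. Given a closed point $y\in Y$, let $Q_y$ be its restriction to $\{y\}\times Y$. Let $Y^g\subset Y$ be the set of points $y$ which are isolated in $\supp(Q_y)$. It is open, by semicontinuity of fiber dimension.

\begin{lem}\label{lem-BM}
\begin{enumerate}
\item Every curve in $\supp(Q_y)$ is vertical. Every irreducible component of $\supp(Q_y)$, other than $\{y\}$, has dimension at least two.
\item For general $y$ we have $\supp(Q_y)=\{y\}$.
\item $Y^g$ is smooth with trivial canonical bundle. If $y\in Y^g$, then $Q_y^\vee$ is isomorphic to $\OO_y$ near $y$.
\end{enumerate}
\end{lem}

\begin{proof}
We follow \cite{BrM} and \cite[Sec.~6]{BKR}.

(1) Sheaves on different fibers of $\pi_1$ are orthogonal, which gives the first assertion. A non-zero homomorphism $\W_y\to\W_{y'}$ can be scaled so that its reduction is non-zero. The reduction is then an isomorphism of stable sheaves, and so $y=y'$. For $y'\neq y$ the group $\Hom$ thus vanishes, and by duality so does $\Ext^{2n}$. Away from $y$, the complex $Q_y$ therefore has length at most $2n-2$. The new intersection theorem bounds the codimension of the components of its support by $2n-2$.

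(2) If $y$ specializes to a point of $X^\circ$, then $\supp(Q_y)$ is finite, by (\ref{eq-orth}). Finiteness is an open condition on $y$, and (1) applies.

(3) The sheaf $\mathcal H^0(Q_y^\vee)$ corepresents homomorphisms from $\W_y$ to the family $\W$. It is $\OO_y$, because $\Y$ is a closed subscheme of a fine moduli space. For $y\in Y^g$ we thus have a free complex of length $\dim Y$ over $\OO_{Y,y}$, with homology of finite length, whose zeroth homology is the residue field. By \cite[Sec.~5]{BrM} the local ring is regular and the complex resolves the residue field.

The identity of $\W$ gives a map $Q^\vee\to\OO_\Delta$. By the above and (1), it is an isomorphism near the diagonal of $Y^g$. Dualizing gives $Q\cong\Delta_*\omega_{Y^g}^{-1}[-2n]$ there, whereas (Q4) gives $Q\cong\OO_\Delta[-2n]$.
\end{proof}

\begin{lem}\label{lem-model}
After a finite extension of $R$, there is a smooth projective $R$-scheme $\Z$, with special fiber isomorphic to $X$, whose generic fiber $Z:=\Z_\KK$ is birational to $Y$. If $Y\xleftarrow{g}\tilde Y\xrightarrow{\rho}Z$ is a common resolution, then $g^*\lambda$ is numerically the pullback of an ample class on $Z$.
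\end{lem}

\begin{proof}
\underline{Step 1:} Write $\lambda=A+E$, with $A$ ample and $E$ effective. All vertical curves lie in the support of $E$. Every point of $Y\setminus Y^g$ lies on such a curve. A prime divisor $D\subset Y\setminus Y^g$ is therefore a component of $E$ and is covered by vertical curves. So $\lambda^{2n-1}\cdot D=0$. By Lemma \ref{lem-BM}(3), every resolution $g:\tilde Y\to Y$ satisfies
\begin{equation}\label{eq-K}
K_{\tilde Y}\cdot(g^*\lambda)^{2n-1}=0 .
\end{equation}

The variety $Y$ is not uniruled, since $\Y_0$ has a component birational to $X$. Hence $K_{\tilde Y}$ is pseudo-effective \cite{BDPP}. Let $N$ be the movable part of its divisorial Zariski decomposition. Then $N\cdot(g^*\lambda)^{2n-1}=0$. Write $g^*\lambda=\tilde A+\tilde E$, with $\tilde A$ ample and $\tilde E$ effective. The product of $N\cdot\tilde E$ with nef classes is non-negative. Replacing the factors $g^*\lambda$ by $\tilde A$ one at a time gives $N\cdot\tilde A^{2n-1}=0$, so $N\equiv0$. Thus $K_{\tilde Y}$ has numerical dimension zero. By \cite{Dr,Go}, $Y$ has a terminal model $Z$ with torsion canonical class.

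\underline{Step 2:} By \cite{KNX}, after a finite base change $Z$ extends to a projective $R$-scheme $\Z$, with $\Z_0$ reduced, $(\Z,\Z_0)$ log canonical, and $K_\Z\sim_\QQ0$. In particular $\Z$ is klt. We now argue as in \cite[Sec.~1]{KLSV}; see \cite{LM} for the minimal model program over $R$.

Exceptional divisors over a klt scheme are uniruled. The divisor $X^\circ\subset\Y$ must therefore appear as a component $V$ of $\Z_0$. On the normalization of $V$, the sum of the canonical class and the different is numerically trivial. As $V$ is not uniruled, the different vanishes and the normalization has canonical singularities. By inversion of adjunction, $V$ is normal and meets no other component. So $V=\Z_0$.

A $\QQ$-factorial terminalization of $V$ is a minimal model of $X$, and so is isomorphic to $X$ in codimension one. Every big divisor on $X$ is ample. Hence the terminalization is $X$, and $X\to V$ is an isomorphism. Thus $\Z$ is smooth over $R$.

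\underline{Step 3:} The class $\lambda_Z:=\rho_*g^*\lambda$ is big. Its specialization to $X$ is big, hence ample, so $\lambda_Z$ is ample. By the negativity lemma, $\rho^*\lambda_Z=g^*\lambda+E'$, with $E'$ effective and $\rho$-exceptional. Every $\rho$-exceptional divisor occurs in $K_{\tilde Y}$ with a positive coefficient. So (\ref{eq-K}) gives $E'\cdot(g^*\lambda)^{2n-1}=0$. Consequently
\[
\rho^*\lambda_Z\cdot(g^*\lambda)^{2n-1}=\lambda^{2n}\leq\lambda_Z^{2n}.
\]
This forces equality in the Khovanskii--Teissier inequality for the nef and big classes $\rho^*\lambda_Z$ and $g^*\lambda$. They are numerically equal, by \cite[Theorem D]{BFJ}.
\end{proof}

\subsection{There are no vertical curves}\label{sec-vertical}

\begin{lem}\label{lem-novertical}
$Y$ contains no vertical curve. Consequently $Y=Y^g\cong Z$, and $Q_y^\vee\cong\OO_y$ for every $y\in Y$.
\end{lem}

\begin{proof}
Extend $\tilde Y$ to a flat projective $R$-scheme $\tilde\Y$ with morphisms $g$ to $\Y$ and $\rho$ to $\Z$. Pull $W$ and $Q$ back by $g$. The objects $R\rho_*W$ and $R\rho_*(W^\vee)$ of $D^b(\Z_0\times X)$ define cohomological transforms
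\[
\phi:H^*(\Z_0,\QQ)\to H^*(X,\QQ),\qquad \phi':H^*(X,\QQ)\to H^*(\Z_0,\QQ).
\]
Up to the order of the factors, the kernel of $\phi'\phi$ is the special fiber of the complex $R(\rho\times\rho)_*Q$ on the smooth $R$-scheme $\Z\times_R\Z$.

By Lemma \ref{lem-model}, $\rho$ contracts exactly the curves of $\tilde Y$ on which $g^*\lambda$ has degree zero. Fix $z\in Z$. The fiber $\rho^{-1}(z)$ is connected, so all its points specialize over one point $b\in B_1$. Let $\Sigma_z\subset\tilde Y$ be the closed set of points whose module is not orthogonal to the module of some point of $\rho^{-1}(z)$. All points of $\Sigma_z$ specialize over $b$. Hence $\rho(\Sigma_z)$ is finite.

The support of $R(\rho\times\rho)_*Q$ in $Z\times Z$ is thus finite over each factor. Over a dense open subset of $Z$ the complex is $\OO_\Delta[-2n]$, by Lemma \ref{lem-BM}. Its Chern character is therefore $[\Delta]$ plus terms of higher degree. So $\phi'\phi$ is unipotent and $\phi'$ is surjective. As $\Z_0\cong X$, the map $\phi'$ is bijective.

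Let $C\subset\rho^{-1}(z)$ be a curve, with closure $\C$, and set $G:=G_{\C_0}$. The transform of $G$ is the special fiber of a complex on $\Z$ whose generic fiber is supported on the finite set $\rho(\Sigma_z)$. So $\phi'(v(G))$ is a multiple of the class of a point. Taking a point in place of $C$ shows the same for $\phi'(w)$. Injectivity of $\phi'$ gives $v(G)\in\QQ w$.

Now (\ref{eq-degree}) and (\ref{eq-Lambda}) give $g^*\Lambda\cdot C=0$, so $g$ contracts $C$. A vertical curve of $Y$ would be the image of such a curve $C$. Hence there is none, and Lemma \ref{lem-BM} applies at every point of $Y$. Finally, $g$ and $\rho$ are birational morphisms to smooth varieties which contract the same curves, so $Y\cong Z$.
\end{proof}

\subsection{Comparing the two fibrations}\label{sec-equiv}

\begin{proof}[Proof of Theorem \ref{thm-kernel}]
The construction applies to both fibrations, with the same algebroid $\A$. We get varieties $Y_1,Y_2$ over $\KK$ and families $\W_1,\W_2$.

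Let $\D$ be the direct limit, over finite extensions $R'$ of $R$, of the categories $D^b_{coh}(\A\otimes_RR')$ with $\hbar$ inverted. It is $\KK$-linear with Serre functor $[2n]$, by (Q4). The family $\W_i$ defines a functor $\Phi_i:D^b(Y_i)\to\D$, whose left adjoint is
\[
\Phi_i^L(G)=R\Hom(G,\W_i)^\vee .
\]
The Serre functor of $D^b(Y_i)$ is $[2n]$ as well, so $\Phi_i^L$ is also a right adjoint. Lemma \ref{lem-novertical} says that $\Phi_i^L\Phi_i(\OO_y)\to\OO_y$ is an isomorphism for every $y$. The $\OO_y$ form a spanning class, so $\Phi_i$ is fully faithful \cite[Ch.~1]{Hu3}.

By Serre duality, the image of each $\Phi_i$ is an orthogonal direct factor of $\D$. It is indecomposable, as $Y_i$ is connected. The two images are not orthogonal, because $\chi(\W_{1,y},\W_{2,y'})$ is a non-zero multiple of $\int_X\eta_1^n\eta_2^n$. They therefore coincide, and $\Phi_2^L\Phi_1$ is an equivalence.

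A fiber of $\pi_1$ meets a fiber of $\pi_2$ in a finite set. By the perversity in (Q4), $\Ext^*_\D(\W_{1,y},\W_{2,y'})$ is concentrated in degree $n$ for all $y$ and $y'$. So the equivalence sends each $\OO_y$ to a vector bundle, up to a fixed shift. Its kernel is then a shifted vector bundle.

Choose an isomorphism $\KK\cong\CC$ which is the identity on a countable algebraically closed field of definition of $X$. By Lemma \ref{lem-model} and Lemma \ref{lem-novertical}, each $Y_i$ becomes a complex variety deformation equivalent to $X$.
\end{proof}

\section{Deforming a Fourier--Mukai kernel}

In Section \ref{sec-semireg} we prove a semiregularity statement in which the gerbe is allowed to vary. In Section \ref{sec-spread} we use it to transport the kernel of Theorem \ref{thm-kernel} to very general members of lattice polarized families.

\subsection{Semiregularity of twisted complexes}\label{sec-semireg}
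Sheaves twisted by $\alpha\in H^2(X,\mu_r)$ are regarded as sheaves on the corresponding $\mu_r$-gerbe. The rational Chow ring of the gerbe is $\CH(X)$, and $ch$ denotes the Chern character on the gerbe. For a twisted vector bundle $E$, it is an $r$-th root of the Chern character of the untwisted bundle $E^{\otimes r}$. It is computed in cohomology by Chern--Weil theory. The Mukai vector takes convolution of kernels to composition of correspondences.

Let $M$ be a projective manifold and $\fM$ a formal deformation of it over $\CC[[t]]$. View $\fM$ as a formal family of complex structures on $M$. Let $F^1$ be the ideal generated by the forms of type $(1,0)$ in the smooth de Rham algebra $\mathcal E^*[[t]]$, and let $F^p$ be its $p$-th power. Then $\mathcal E^*[[t]]/F^1$ is the Dolbeault resolution of $\OO_\fM$.

Let $\beta$ be a closed $(1,1)$-form on $M$. Its image in this resolution is divisible by $t$. Its exponential is thus a gerbe on $\fM$, trivial modulo $t$. An $\alpha$-twisted complex on $M$ \emph{lifts to} $(\fM,\beta)$ if it is the restriction of a perfect complex on $\fM$, twisted by $\alpha$ and by this gerbe. A class \emph{remains Hodge} if its component of degree $2p$ lies in $F^p$, for all $p$.

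A complex $E$ is \emph{semiregular} if the map
\[
\Ext^2(E,E)\to\bigoplus_pH^{p+2}(M,\Omega^p),\qquad \omega\mapsto{\rm tr}(\omega\cdot\exp{\rm At}(E))
\]
is injective. The following is a variant of the theorems of Buchweitz--Flenner and Pridham \cite{BF,Pr}.

\begin{lem}\label{lem-semireg}
\begin{enumerate}
\item If $E$ lifts to $(\fM,\beta)$ modulo $t^2$, then $e^{-\beta}ch(E)$ remains Hodge modulo $t^2$.
\item If $E$ is semiregular and $e^{-\beta}ch(E)$ remains Hodge, then $E$ lifts to $(\fM,\beta)$.
\end{enumerate}
\end{lem}

\begin{proof}
We suppress the factors $2\pi i$. Represent $E$ by a bounded complex of twisted vector bundles. A lift is given by a superconnection $\nabla$ of total degree one on the underlying smooth graded bundle, with coefficients in $\mathcal E^*[[t]]$, satisfying $\nabla^2\equiv\beta$ modulo $F^1$ \cite{Bl}.

Suppose that this congruence holds modulo $t^k$. Then
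\[
\nabla^2-\beta\equiv\Theta+t^k\omega\pmod{t^{k+1}},
\]
where $\Theta$ has coefficients in $F^1$. Here $\omega$ represents the obstruction in $\Ext^2(E,E)$, and $\Theta$ represents the Atiyah class modulo $(t,F^2)$. For $p\geq1$ we have
\[
{\rm str}(\nabla^2-\beta)^p\equiv p\,t^k\,{\rm str}(\omega\,\Theta^{p-1})\pmod{F^p,\ t^{k+1}}.
\]
The left hand side is closed. It represents $p!$ times the component of degree $2p$ of $e^{-\beta}ch(E)$.

The Hodge to de Rham spectral sequence of $\fM$ degenerates, and its terms are free over $\CC[[t]]$. So this component lies in $F^p$ modulo $t^{k+1}$ if and only if ${\rm tr}(\omega\cdot{\rm At}(E)^{p-1})$ vanishes in $H^{p+1}(M,\Omega^{p-1})$. The case $k=1$ gives (1). Under the hypotheses of (2), the class of $\omega$ vanishes, so we can correct $\nabla$ at order $t^k$ and continue.
\end{proof}

\begin{lem}\label{lem-kernel-semireg}
The kernel $E$ of an equivalence between twisted derived categories of projective IHSMs $X$ and $Y$ is semiregular, and $\Ext^1(E,E)=0$.
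\end{lem}

\begin{proof}
The Serre dual of the semiregularity map is contraction with $\exp{\rm At}(E)$. Under the Hochschild--Kostant--Rosenberg isomorphism, this is the natural map $HH^{4n-2}(X\times Y)\to\Ext^{4n-2}(E,E)$ \cite{Ca}. The twist does not affect this description, as $\alpha^{-1}\boxtimes\alpha$ is canonically trivial near the diagonal. Convolution with $E$ is an equivalence, so already $HH^*(X)\to\Ext^*(E,E)$ is an isomorphism. Finally, $HH^1(X)=0$.
\end{proof}

\subsection{Twisted Fourier--Mukai partners}\label{sec-spread}
Let $\g_X=\g_{X,-2}\oplus\g_{X,0}\oplus\g_{X,2}$ be the Looijenga--Lunts--Verbitsky algebra acting on $H^*(X,\QQ)$ \cite{LL,Ve1}. It is the orthogonal Lie algebra of the sum of $H^2(X,\QQ)$ and a hyperbolic plane. Both $\g_{X,\pm2}$ are copies of $H^2(X,\QQ)$, and $\g_{X,2}$ acts by cup product. The \emph{period plane} of $X$ is the real plane spanned by the real and imaginary parts of $\sigma$.

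\begin{prop}\label{prop-spread}
Let $X$ be as in Theorem \ref{thm-main}, and assume that its period plane contains no non-zero rational vector. After replacing $X$ by a birational IHSM, there are a projective IHSM $Y$ and an equivalence $\Phi:D^b(X,\alpha)\to D^b(Y,\alpha')$, whose action $\varphi$ on cohomology satisfies $\varphi^{-1}\g_{Y,2}\,\varphi=\g_{X,-2}$.
\end{prop}

\begin{proof}
Let $E$ be the bundle on $Y_1\times Y_2$ given by Theorem \ref{thm-kernel}, and let $r$ be its rank. Set $\kappa(E):=ch(E)e^{-c_1(E)/r}$. Let $\varphi$ be the correspondence $\kappa(E)\sqrt{td}$.

\underline{Step 1:} We adapt \cite[Sec.~4 and 5]{Ma1}. By \cite[Theorem A]{Ta}, $\varphi$ conjugates $\g_{Y_1}$ to $\g_{Y_2}$. The class $\varphi([pt])$ generates an irreducible submodule, and its component of degree zero is $r\neq0$. That submodule is thus the one generated by $1$. The line through $\varphi([pt])$ has a parabolic stabilizer, so it lies in the closed orbit. Hence $\varphi([pt])=re^x$ for some $x\in H^2$, and $x=0$ by the definition of $\kappa(E)$.

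The same argument applies to $\varphi^{-1}$. So $\varphi$ exchanges the lines through $1$ and $[pt]$. It therefore carries $\g_{Y_1,j}$ to $\g_{Y_2,-j}$ for each $j$. The resulting map $\psi:H^2(Y_1,\QQ)\to H^2(Y_2,\QQ)$ intertwines the two orthogonal Lie algebras and the two Hodge structures. It is thus a Hodge similarity, necessarily with positive multiplier.

Identify the Kuranishi spaces of $Y_1$ and $Y_2$ with a single germ $S$, using $\psi$ and local Torelli. The Hodge decomposition of $H^*(Y_{i,t})$ is defined by an element of $\g_{Y_i,0}\otimes\CC$, which is determined by the period. These two elements correspond under $\varphi$. Hence $\kappa(E)$ is a Hodge class on $Y_{1,t}\times Y_{2,t}$ for every $t\in S$.

\underline{Step 2:} Apply Lemmas \ref{lem-semireg}(2) and \ref{lem-kernel-semireg}, with $\beta$ representing $c_1(E)/r$. They show that $\mathbb P(E)$ extends along every formal arc in $S$. The relative Kuranishi space of $\mathbb P(E)$ is a closed subspace of $S$, since $\Ext^1(E,E)=0$. It is therefore all of $S$.

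Lifting the transition functions to $SL_r$ gives $\mu_r$-twisted bundles $E_t$ with $ch(E_t)=\kappa(E)$. The twist is a product of classes from the two factors, which are simply connected. The cones of the two adjunction maps to the structure sheaves of the diagonals vanish at $t=0$, and hence for small $t$. If $Y_{1,t}$ is projective, then so is $Y_{2,t}$ \cite{Hu1}, and $E_t$ is the kernel of an equivalence.

\underline{Step 3:} The monodromy group is arithmetic and $b_2\geq5$. By the assumption on the period plane, the monodromy orbit of the period of $X$ is dense in the period domain \cite{Ve3,BL}. It thus meets $S$. By the global Torelli theorem \cite{Ve2}, $X$ is birational to some $Y_{1,t}$.
\end{proof}

\section{Autoequivalences which act trivially on cohomology}\label{sec-trivial}

\begin{proof}[Proof of Theorem \ref{thm-trivial}]
\underline{Step 1:} (The deformation.) Let $h$ be an ample class. Choose a formal deformation $\fX$ of $X$ over $\CC[[t]]$ whose Kodaira--Spencer class contracts $\sigma$ to $h$. Contraction with that class is a derivation $\delta$ of $H^*(X,\CC)$. The class $\delta(h)$ is a non-zero multiple of $\bar\sigma$, as $q(h)\neq0$.

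The set $H^*(X,\QQ)$ is countable. We can therefore choose $\gamma\in\CC$ such that every rational class $a$ with
\begin{equation}\label{eq-gamma}
\delta(a)=\gamma\,\delta(h)\,a
\end{equation}
satisfies $\delta(a)=0$ and $\bar\sigma a=0$. For such $a$, complex conjugation gives $\sigma a=0$. Applying $\delta$ then gives $ha=0$.

Consider a twisted coherent sheaf on $(\fX,\gamma h)$ without $t$-torsion. By Lemma \ref{lem-semireg}(1), the Chern character of its special fiber satisfies (\ref{eq-gamma}). It is thus annihilated by $h$. So \emph{every such sheaf has finite support}.

Let $h_1,h_2$ be the two pullbacks of $h$ to $X\times X$, and set $\beta:=\gamma(h_2-h_1)$. In cohomology we have $e^{-\beta}ch(K)=\Delta_*(td_X^{-1})$, which remains Hodge on $\fX\times\fX$. By Lemmas \ref{lem-semireg} and \ref{lem-kernel-semireg}, $K$ lifts to a complex $\K$ on $(\fX\times\fX,\beta)$. Let $\F^i$ be the quotient of $\mathcal H^i(\K)$ by its $t$-torsion. In the Grothendieck group of twisted sheaves on $X\times X$ we have
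\begin{equation}\label{eq-Kclass}
[K]=\sum_i(-1)^i[\F^i/t\F^i].
\end{equation}

\underline{Step 2:} (The image of a point.) Let $x$ be a point of $\fX$ with values in a finite extension $R'$ of $\CC[[t]]$. Let $\K_x$ be the restriction of $\K$ to $\{x\}\times\fX$. Apply Step 1 to its cohomology sheaves modulo torsion, regarded over $\CC[[t]]$. It shows that $\K_x[1/t]$ has cohomology of finite length. This complex is not zero, since the Chern character of the special fiber of $\K_x$ is the class of a point.

The special fiber of $\K_x$ is the image of a skyscraper sheaf under an equivalence. By semicontinuity, $\K_x[1/t]$ has only scalar endomorphisms and no negative self-extensions. A complex with cohomology of finite length and with these properties is a shifted skyscraper sheaf of length one \cite[Lemma 4.5]{Hu3}.

\underline{Step 3:} (The sheaves $\F^i$.) Let $O$ be a local ring of $\fX\times\fX$, and let $\mathfrak p$ be a maximal ideal of $O[1/t]$ in the support of $\K$. After a finite base change, $\mathfrak p$ is given by a pair of $R'$-points $(x,y)$. By Step 2 and Nakayama's lemma, $\K_{\mathfrak p}$ is a shift of a cyclic module $O_{\mathfrak p}/I$. Coordinates centered at $x$ form a regular sequence on this module, and the quotient is the residue field. So $O_{\mathfrak p}/I$ is regular of dimension $2n$, with the same completion as the generic fiber of $\fX$ at $x$.

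It follows that each non-zero $\F^i$ has support of pure relative dimension $2n$, and is torsion free over the first factor. Its support thus maps onto the first factor, since otherwise the coherent direct image of its structure sheaf would be torsion. Over a general point of $X$ all the $\F^i$ are finite and flat, and Step 2 shows that their ranks add up to one. Hence exactly one of them, $\F$, is non-zero.

The cycle of $\F/t\F$ has the form $Z=\Gamma_g+Z'$. Here $\Gamma_g$ is the graph of a rational map $g$, and no component of the effective cycle $Z'$ dominates the first factor. By (\ref{eq-Kclass}), $Z$ is cohomologous to $\Delta$, and $\F$ lies in even degree.

\underline{Step 4:} (The map $g$ is an automorphism.) We argue as in \cite{Hu1}. We have $g^*\sigma=Z^*\sigma=\sigma$, so $g$ is birational. Moreover $h=Z^*h=g^*h+E$, where $E$ is an effective divisor or zero. Then
\[
0=q(h)-q(g^*h)=q(h,E)+q(h,g_*E).
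\]
An ample class pairs positively with every non-zero effective divisor, so $E=0$. Thus $g^*h=h$, and $g$ is an automorphism. Now $\Gamma_g$ and $\Delta$ have the same degree with respect to $h_1+h_2$. So $Z'=0$, and $g$ acts trivially on cohomology.

\underline{Step 5:} The support of $\F$ is now finite and birational over $\fX$, hence isomorphic to $\fX$. On it $\F$ is torsion free of rank one. It becomes invertible after inverting $t$, by Step 3. Its double dual is a twisted line bundle $\mathcal L$, and $\mathcal L/\F$ is $t$-torsion. By (\ref{eq-Kclass}), $[K]$ is the class of the twisted line bundle $\mathcal L/t\mathcal L$ on $\Gamma_g$. Hence $v(K)$ is the direct image from $\Gamma_g$ of $e^\ell$, for some $\ell\in\CH^1(X)$. The cohomology class of $\ell$ vanishes by hypothesis, and so $\ell=0$.
\end{proof}

\section{The weak splitting property}\label{sec-proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
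\underline{Step 1:} (Reduction to Picard number two.) We prove (\ref{eq-wsp}), and may assume that the Picard number is at least two. Consider the planes $N\subset\NS(X)_\QQ$ which contain an ample class. The isotropic vectors of the spaces $N_\CC$ are Zariski dense in the isotropic cone of $\NS(X)_\CC$. So it suffices to fix $N$ and to show that $D_\pm^{n+1}=0$, where $D_\pm$ span the two isotropic lines of $N_\CC$.

The pair $(X,N)$ belongs to a projective family over an irreducible base, whose periods fill an open subset of the period domain of $N^\perp$. The points of the base over which $D_\pm^{n+1}$ vanishes in the Chow group form a countable union of closed subvarieties. It thus suffices to prove the vanishing outside a set of measure zero. As $N^\perp$ has rank at least three, we may assume that $\NS(X)_\QQ=N$ and that the period plane contains no non-zero rational vector. We may also replace $X$ by a birational IHSM, which has an isomorphic graded Chow ring \cite{Ri1}.

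Suppose that $N$ is isotropic over $\QQ$. Then $\NS(X)$ has only finitely many vectors of each non-zero square. So there are finitely many walls \cite{AV2}, and every isotropic class in the closure of the birational K\"ahler cone is nef on some birational model. By SYZ it defines a rational Lagrangian fibration, and the theorem of Rie\ss\ \cite{Ri2} applies.

We may therefore assume that $N$ is similar to the norm form of a real quadratic field $\mathsf k$.

\underline{Step 2:} (The group action.) Let $\Phi:D^b(X,\alpha)\to D^b(Y,\alpha')$ be given by Proposition \ref{prop-spread}. Denote by $\varphi$ also the isomorphism which it induces on Chow groups. Given $a\in N$ and $b\in\NS(Y)_\QQ$, define nilpotent operators on $\CH(X)$, and on $H^*(X,\QQ)$, by
\[
e_a(z):=a\cdot z,\qquad f_b(z):=\varphi^{-1}(b\cdot\varphi(z)).
\]

In cohomology these are exactly the Hodge classes of $\g_{X,2}$ and of $\g_{X,-2}$. They generate the orthogonal Lie algebra of the sum of $N$ and a hyperbolic plane, which is $\mathfrak{sl}_2(\mathsf k)$. Identify $N$ and $\NS(Y)_\QQ$ with $\mathsf k$, so that $e_a$ and $f_b$ are the strictly upper and lower triangular matrices with entries $a$ and $b$. After scaling $D_\pm$, the operators $e_\pm$ are multiplication by $D_\pm$. The action on cohomology integrates to an action of $SL_2(\mathsf k)$.

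Choose a non-zero ideal $\mathfrak a$ contained in both $\NS(X)$ and $\NS(Y)$, and let $G$ be the free product of two copies of $\mathfrak a$. Map $G$ to the group of autoequivalences of $D^b(X,\alpha)$ as follows. The first copy acts by line bundles on $X$. The second acts by line bundles on $Y$, conjugated by $\Phi$. On $\CH(X)$ the two copies act by $\exp(e_a)$ and $\exp(f_b)$.

Let $G_0$ be the kernel of the map $G\to SL_2(\mathsf k)$ given by $u^\pm$. It acts trivially on cohomology. By Theorem \ref{thm-trivial}, it acts on $\CH(X)$ through automorphisms of $X$. So the space of invariants
\[
V:=\CH(X)_\CC^{G_0}
\]
contains $1$. It is preserved by $G$, as $G_0$ is normal. Taking logarithms, it is preserved by $e_\pm$ and $f_\pm$. By Proposition \ref{prop-sl2}, the operators $e_+$ and $f_+$ generate an action of $\mathfrak{sl}_2$ on $V$.

\underline{Step 3:} (The vanishing.) The operators $e_+$ and $f_+$ are nilpotent, so $V$ is a direct sum of finite dimensional irreducible $\mathfrak{sl}_2$-modules. Let $z$ be the component of $1\in V$ in the sum of the irreducible submodules of dimension $n+1$.

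The cycle class map is equivariant. In cohomology the class $1$ is annihilated by $f_+$. It generates an irreducible module of dimension $n+1$, since $D_+^n\neq0$ and $D_+^{n+1}=0$ there. Hence the cohomology class of $z$ is $1$, and so $z$ is invertible in the ring $\CH(X)_\CC$. Finally,
\[
D_+^{n+1}\cdot z=e_+^{n+1}(z)=0 ,
\]
and therefore $D_+^{n+1}=0$. The same argument applies to $D_-$.
\end{proof}

\end{document}
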